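# Non-reduced components of Hilbert schemes of smooth curves: exact structure, and universality in a fixed projective space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choi, Iliev and Kim constructed non-reduced components of the Hilbert scheme from curves through the vertex of a cone over a curve of genus $\gamma$ and degree $e\ge4\gamma+5$. We show that these components have multiplicity exactly two, and that they already exist for $e\ge\gamma+12$. We then show that, for every fixed $r\ge4$, every singularity of finite type over $\mathbb Z$ occurs, up to smooth factors, at a smooth projectively normal curve in $\mathbb P^r$. For smooth curves in $\mathbb P^3$ we prove universality up to a nilpotent thickening.

## 1. Introduction

We work over $\mathbb C$, and curves are connected. For $X\subset\mathbb P^r$, let $R_X$ be the completed local ring of $\operatorname{Hilb}(\mathbb P^r)$ at $[X]$. An irreducible component $\mathcal H$ has two basic invariants:

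- its *multiplicity* $\mu$, the length of the local ring at its generic point;
- its *excess* $\delta=h^0(N_X)-\dim\mathcal H$ for general $[X]\in\mathcal H$, which is the embedding dimension of that local ring.

Always $\mu>\delta$, and $\mathcal H$ is non-reduced exactly when $\delta\ge1$.

### Known results

Mumford [Mu] found the first non-reduced component, in $\mathbb P^3$. For $r\ge4$ the best previous results I know are the following.

- Choi, Iliev and Kim [CIK2], following a suggestion in [CLM], used curves through the vertex of a cone that cover its base three times. They extended this to $m$-fold covers, $m\ge3$, in [CIK3, Theorem B$_m$]; double covers are treated in [CIK1]. The base has genus $\gamma\ge3$ and degree $e\ge4\gamma+5$, so $r=e-\gamma+1\ge3\gamma+6\ge15$. The curves are projectively normal and $\delta=1$. These theorems do not determine $\mu$.
- Nasu constructed non-reduced components in $\mathbb P^4$, and recently components with $\delta=3$ in $\mathbb P^5$. See [Na] and its references.
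- Vakil [Va] proved that every singularity type of finite type over $\mathbb Z$ occurs for smooth curves in *some* projective space. He asked whether this holds for curves in $\mathbb P^3$.

### New results

Let $Y\subset\mathbb P^{r-1}$, $r\ge4$, be a smooth, non-degenerate, linearly normal curve of degree $e$ and genus $\gamma\ge1$. Let $F\subset\mathbb P^r$ be a cone over $Y$ with vertex $P$. Let $S$ be the blow-up of $F$ at $P$, with ruling $\pi:S\to Y$ and hyperplane class $H$.

**Theorem A.** *Assume $H^1(\mathcal O_Y(1))=0$ and $h^0(N_{Y/\mathbb P^{r-1}}(-1))=r$. Let $m\ge3$, and let $q\in Y$ be a point that is not a flex. Let $X\subset F$ be the image of any smooth curve $C\in|mH+\pi^*q|$. Then $X$ is smooth of degree $me+1$ and genus $\binom m2e+m\gamma$, and*
$$R_X\cong\mathbb C[[t_1,\dots,t_n,\varepsilon]]/(\varepsilon^2),\qquad n=r^2+r+\binom{m+1}2e-(m-4)\gamma+2m-3 .$$

Define $e_0(\gamma)$ by the following table.

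| $\gamma$ | $3$ | $4$ | $5$ | $6,7,8$ | $\ge9$ |
|---|---|---|---|---|---|
| $e_0(\gamma)$ | $14$ | $15$ | $12$ | $\gamma+12$ | $\gamma+9$ |

A general line bundle $L$ of degree $e\ge e_0(\gamma)$ on a general curve of genus $\gamma$ is very ample and non-special. By [CLM, Propositions 2.1 and 2.12], the Gaussian map $\Phi_{\omega,L}$ is surjective, and hence $h^0(N_Y(-1))=e-\gamma+1$. So Theorem A gives:

**Corollary A′.** *Let $\gamma\ge3$, $e\ge e_0(\gamma)$ and $m\ge3$. The Hilbert scheme of smooth curves of degree $me+1$ and genus $\binom m2e+m\gamma$ in $\mathbb P^{e-\gamma+1}$ has a component of dimension $n$ with $\delta=1$ and $\mu=2$.*

For $e\ge4\gamma+5$ these are the components of [CIK2, CIK3]. For $m=3$ we get $n=r^2+7e+4$, as in [CIK2]. (The dimension formula printed in [CIK3] is smaller by one, also for $m=3$.) The multiplicity and the larger range are new.

Write $R\approx R'$ if $R[[x_1,\dots,x_a]]\cong R'[[y_1,\dots,y_b]]$ for some $a,b$. An *arithmetic singularity* is the completed local ring of $Z_{\mathbb C}$ at a closed point, where $Z$ is a scheme of finite type over $\mathbb Z$.

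**Theorem B.** *For every $r\ge4$ and every arithmetic singularity $T$, there is a smooth, non-degenerate, projectively normal curve $X\subset\mathbb P^r$ with $R_X\approx T$.*

The bound $r\ge4$ is optimal, because projectively normal curves in $\mathbb P^3$ are unobstructed [El]. Without projective normality, the statement follows quickly from Vakil's theorem on surfaces (§4). The main new step is Proposition 4.

**Theorem C.** *For every arithmetic singularity $T$, there are a smooth curve $C\subset\mathbb P^3$ and a nilpotent ideal $I\subset R_C$ with $R_C/I\approx T$. In particular $(R_C)_{\rm red}\approx T_{\rm red}$.*

This answers Vakil's question up to nilpotents. I do not claim that $I$ can be taken to be zero.

**Corollary D.** *Let $\mu>\delta\ge1$ be integers. For every $r\ge4$, $\operatorname{Hilb}(\mathbb P^r)$ has a component of multiplicity exactly $\mu$ and excess exactly $\delta$ whose general member is a smooth, non-degenerate, projectively normal curve. In $\mathbb P^3$ there is a component of smooth curves with multiplicity at least $\mu$ and excess at least $\delta$.*

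Thus [CIK2] realizes $\delta=1$ for $r\ge15$, while Corollary D realizes every triple $(r,\mu,\delta)$ that is possible for a non-reduced component of smooth projectively normal curves.

**Sources of ideas.** The tangent space count in §3 follows [CIK2, CIK3]. The obstruction argument there replaces their use of syzygies and of Pinkham's theorem. Passing from surfaces to curves of high degree goes back to [FP, Va]. Section 5 uses syzygy bundles and Bourbaki sequences, as in liaison theory. Obstructed deformations of open surfaces were used in [MN, Na]. The very recent preprint [SC] also deforms finite maps from surfaces to $\mathbb P^3$. I know it only in part and cannot exclude overlap with Theorem C; nothing from it is used here.

## 2. Conventions

Deformation functors are defined on Artin local $\mathbb C$-algebras $A$ with residue field $\mathbb C$. Throughout, $A'\to A$ is a small extension with kernel $J\cong\mathbb C$. The functors of projective objects considered below have hulls, by Schlessinger's criterion. If a morphism between two such functors is smooth, their hulls are equivalent under $\approx$. We write $\operatorname{Hilb}_X$ for the functor pro-represented by $R_X$, and $H^i_*(G)=\bigoplus_jH^i(G(j))$. For standard deformation theory see [Ha].

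## 3. Proof of Theorem A

Put $L=\mathcal O_Y(1)$ and $N=N_{Y/\mathbb P^{r-1}}$. Let $Y_0\subset S$ be the exceptional curve, so that $H\sim Y_0+\pi^*L$. For $k\ge1$,
$$\pi_*\mathcal O(kY_0)=\bigoplus_{i=0}^kL^{-i},\qquad R^1\pi_*\mathcal O(-kY_0)=\bigoplus_{i=1}^{k-1}L^{i}.\tag{1}$$

Smooth curves $C$ as in the theorem exist. Indeed, $H^1(L^i)=0$ for $i\ge1$, so the only base point of the ample system $|mH+\pi^*q|$ is $Y_0\cap\pi^{-1}(q)$. A general member is smooth there because $C\cdot Y_0=1$.

Any smooth member $C$ meets $Y_0$ transversally at this one point, so it maps isomorphically onto $X$. We identify $C$ with $X$, call the point $P$, and put $\varphi=\pi|_C$. The degree and genus follow from intersection numbers and adjunction.

Put the hyperplane of $Y$ at infinity. Choose affine coordinates $x_0,\dots,x_{r-1}$ centred at $P$ so that the line over $q$ is the $x_0$-axis and $Y$ is given near $q$ by
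$$x_j/x_0=\psi_j(x_1/x_0),\qquad \psi_j(t)=O(t^2),\qquad 2\le j\le r-1 .$$
Since $q$ is not a flex, some $\psi_j''(0)\ne0$. The map $S\to\mathbb P^r$ is locally $(s,t)\mapsto(s,st,s\psi_2(t),\dots)$, and $C$ is a graph $t=\tau(s)$ with $\tau(0)=0$.

**Step 1. Sections with poles at $P$.** The map $H^0(T_{\mathbb P^{r-1}}(-1))\to H^0(N(-1))$ is injective, since the tangent lines of $Y$ are not concurrent. By hypothesis it is therefore bijective.

Suppose $0\ne\sigma\in H^0(N(-2))$. Then $\sigma H^0(L)=H^0(N(-1))$ by dimension. This is impossible, since $N(-1)$ is globally generated of rank at least $2$. So $H^0(N(-i))=0$ for all $i\ge2$.

Let $k\in\{1,2\}$. Since $m>k$, we have $\pi_*\mathcal O(kY_0-C)=0$. By (1), $R^1\pi_*\mathcal O(kY_0-C)$ is a sum of bundles $L^{-i}(-q)$ with $i\ge2$. Hence $H^0$ and $H^1$ of $\pi^*N(kY_0-C)$ vanish. Restricting to $C$ gives
$$H^0(\varphi^*N(kP))=H^0(S,\pi^*N(kY_0))=H^0(N)\oplus H^0(N(-1)),\qquad k=1,2.\tag{2}$$
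In particular, *no section of $\varphi^*N$ on $X\setminus P$ has a pole of order exactly two at $P$.*

**Step 2. The tangent space.** Near $P$, the fields $\partial_1,\dots,\partial_{r-1}$ form a frame of $N_X$. Projection from $P$ sends $\sum b_i\partial_i$ to the normal vector of $Y$ with components $(b_j-\psi_j'(\tau)b_1)/s$. The kernel is generated by $\partial_1+\sum_j\psi_j'(\tau)\partial_j$, which is $s^{-1}$ times the image of $\partial_t$. So the normal sequence of $X\setminus P\subset F\setminus P$ extends to
$$0\to\mathcal O_C(C)(P)\to N_X\to\varphi^*N(P)\to0.\tag{3}$$

We have $H^1(\mathcal O_S(C))=\bigoplus_{i=0}^mH^1(L^i(q))=H^1(\mathcal O_Y(q))$. Restriction to $Y_0$ shows that $H^1(\mathcal O_S)$ surjects onto this group. As $H^2(\mathcal O_S)=0$, we get $H^1(\mathcal O_C(C))=0$. Also $H^1(N)=0$, since $N$ is a quotient of $L^{\oplus r}$. Riemann–Roch gives
$$h^0(\mathcal O_C(C))=\binom{m+1}2e-m\gamma+2m+1,\qquad h^0(N)=r^2+4\gamma-4 .$$
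Thus $n=r+h^0(N)+h^0(\mathcal O_C(C))$. By (2) and (3), $h^0(N_X)=n+1$.

**Step 3. A smooth family.** Let $Z$ be the germ of the space of triples consisting of a vertex near $P$, a base curve near $Y$ in the fixed hyperplane, and a curve near $C$ on the blown-up cone. By the two vanishings in Step 2, $Z$ is smooth of dimension $n$.

The map $Z\to\operatorname{Hilb}(\mathbb P^r)$ has injective differential. To see this, let a tangent vector move $P$ by $v$ and $Y$ by $\eta\in H^0(N)$. Its image in (2) is the normal displacement of the cone, namely $(\eta,\bar v)$, where $v\mapsto\bar v$ is the bijection of Step 1. If this image vanishes, the cone is fixed. The vector then lies in $H^0(\mathcal O_C(C))$, which injects into $H^0(N_X)$.

So the analytic local ring of the Hilbert scheme is $\mathbb C\{t_1,\dots,t_n,\varepsilon\}/\mathfrak a$, with $Z=\{\varepsilon=0\}$ and $\mathfrak a\subset(\varepsilon)$. The hypotheses of the theorem hold at all nearby points of $Z$, so the tangent space has dimension $n+1$ at all of them. Hence $\partial G/\partial\varepsilon$ vanishes on $Z$ for every $G\in\mathfrak a$. This means $\mathfrak a\subset(\varepsilon^2)$.

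**Step 4. An obstructed vector.** Since $H^1(\mathcal O_C(C))=0$, some section $b$ of $\mathcal O_C(C)(P)\subset N_X$ does not vanish at $P$. Suppose the corresponding first-order deformation lifts to a deformation $X_2$ over $\mathbb C[\lambda]/(\lambda^3)$.

Away from $P$, the first-order deformation lies in the fixed cone. So local equations of $Y$, pulled back to $X_2$ by the projection, are divisible by $\lambda^2$. Their coefficients define a section $h$ of $\varphi^*N$ on $X\setminus P$.

Near $P$, write $X_2$ as a graph
$$x_0=s,\qquad x_i=x_i(s)+\lambda b_i(s)+\lambda^2c_i(s)\quad(i\ge1),$$
where $b_1(0)\ne0$. The coefficient of $\lambda^2$ in $x_j/s-\psi_j(x_1/s)$ is
$$h_j=\frac{c_j-\psi_j'(\tau)c_1}{s}-\frac{\psi_j''(\tau)\,b_1^2}{2s^2}.$$
So $h$ has a pole of order exactly two, contradicting Step 1.

Therefore $\mathfrak a$ is not contained in the cube of the maximal ideal. Since $\mathfrak a\subset(\varepsilon^2)$, it contains $\varepsilon^2$ times a unit. Hence $\mathfrak a=(\varepsilon^2)$. ∎

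## 4. From surfaces to curves

From now on $S,H,C,N$ have new meanings. We use the following result.

**Theorem (Vakil [Va, Theorem 1.1 (M2a) and §4]).** *For every arithmetic singularity $T$, there is a smooth projective surface $S$ with $K_S$ very ample and $H^1(\mathcal O_S)=0$, whose versal deformation ring is $\approx T$.*

Fix such an $S$ and fix $r\ge3$. Put $H=kK_S$ with $k\gg0$. Let $\nu:S\to\mathbb P^r$ be given by $r+1$ general sections of $H$. The classical theory of general projections [GH, Ch. 4, §6] gives the following.

- The pairs $x\ne y$ with $\nu(x)=\nu(y)$ form a set of dimension at most one.
- For $r\ge4$, $\nu$ is an immersion, meaning that $d\nu$ is everywhere injective.
- For $r=3$, $\nu$ is an immersion outside a finite set $\Sigma$ of pinch points. At these points it has the analytic normal form $(u,v)\mapsto(u,v^2,uv)$.

Put $\Sigma=\emptyset$ if $r\ge4$, and put $U=S\setminus\Sigma$. Let $N$ be the reflexive hull of $\operatorname{coker}d\nu$. It is a vector bundle on $S$ that restricts to the normal bundle of $\nu$ on $U$.

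Let $C\in|mH|$ be general, with $m\gg0$. Then $C$ is smooth and contained in $U$. It contains no pair of points identified by $\nu$, since each pair imposes two conditions. So $\nu$ embeds $C$ in $\mathbb P^r$. By Serre duality and Serre vanishing,
$$H^0(S,N(-C))=H^1(S,N(-C))=0.\tag{4}$$

Let $\mathcal D$ be the functor of deformations $(S_A,\nu_A,C_A\subset S_A)$.

**Lemma 1.** *The hull $R_{\mathcal D}$ satisfies $R_{\mathcal D}\approx T$.*

*Proof.* Since $H^1(\mathcal O_S)=0$, a line bundle on $S$ has at most one extension to $S_A$. Hence $\nu_A^*\mathcal O(1)$ and $\mathcal O(C_A)$ are powers of $\omega_{S_A/A}$, and they extend to any lifting $S_{A'}$. Their sections also extend, because $H^1(H)=H^1(mH)=0$. So $\mathcal D\to\operatorname{Def}(S)$ is smooth. ∎

The next lemma holds both algebraically and analytically.

**Lemma 2.** *Let $(U_A,\nu_A)$ be a deformation of the immersion $\nu|_U$.*

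1. *Its local liftings to $A'$ form a torsor under $N\otimes J$ on $U$. The class of this torsor is the obstruction to a global lifting.*
2. *Suppose $C_A\subset U_A$ deforms $C$, and $C_{A'}\subset\mathbb P^r_{A'}$ lifts its image. Then the local liftings that contain $C_{A'}$ form a subtorsor under $N(-C)\otimes J$.*

*Proof.* Locally on $U$, the map $\nu_A$ is an embedding with image defined by a regular sequence. Liftings have no automorphisms, so isomorphic local liftings glue uniquely. They are obtained by lifting the equations, which gives (1). In (2), the equations are lifted inside the ideal of $C_{A'}$. This is possible, and by flatness two choices differ by elements of $\mathcal I_C\otimes J$. ∎

**Proposition 3.** *If $r\ge4$, then $R_C\approx T$.*

*Proof.* Here $U=S$. By Lemma 2 and (4), the map $\mathcal D\to\operatorname{Hilb}_C$ is smooth. Apply Lemma 1. ∎

## 5. Making a curve projectively normal

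Theorem B follows from Proposition 3 and the next result.

**Proposition 4.** *Let $r\ge4$ and let $C\subset\mathbb P^r$ be any smooth curve. There is a smooth, non-degenerate, projectively normal curve $X$ in the same $\mathbb P^r$ with $R_X\approx R_C$.*

### Construction of $X$

Choose $d\ge5$ such that $H^1(\mathcal I_C(d))=0$ and $\mathcal I_C(d-1)$ is globally generated. General forms $f=(f_1,\dots,f_{r-3})$ in $H^0(\mathcal I_C(d))$ cut out a smooth threefold $V$. Away from $C$ this is Bertini's theorem. Along $C$ it holds because $r-3$ general sections from a generating space of a rank $r-1$ bundle on a curve are everywhere independent.

The threefold $V$ is projectively normal and non-degenerate, and
$$H^1_*(\mathcal O_V)=H^2_*(\mathcal O_V)=0,\qquad\omega_V=\mathcal O_V(c),\quad c=(r-3)d-r-1\ge0 .$$
Call a direct sum of bundles $\mathcal O_V(j)$ *split*.

Let $M$ be a general line bundle of degree $g(C)-1$ on $C$. Then $H^0(M(j))=0$ for $j\le0$, and $H^1(M(j))=0$ for $j\ge0$. Choose generators of $H^0_*(M)$, and then of the module of relations. This gives exact sequences on $V$
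$$0\to K\to F_0\to M\to0,\qquad 0\to E\to F_1\to K\to0\tag{5}$$
that remain exact on $H^0_*$. Here $F_0,F_1$ are split, and $F_0=\bigoplus\mathcal O_V(-n_i)$ with all $n_i\ge1$.

The sheaf $E$ is locally free, since $M$ has local projective dimension two on $V$. By adding redundant generators we may assume that its rank $k$ is at least $2$. From (5),
$$H^1_*(K)=H^1_*(E)=H^2_*(E)=0,\qquad H^2(K(j))\cong H^1(M(j)).\tag{6}$$

Take $m\gg0$, so that $E(m-1)$ is globally generated. Put $F_2=\mathcal O_V(-m)^{k-1}$, and let $\sigma:F_2\to E$ be general. The locus where $\sigma$ drops rank by two has expected codimension six, so it is empty. By generic smoothness, the degeneracy locus $X$ is smooth of codimension two, or empty. We have the Hilbert–Burch sequence
$$0\to F_2\xrightarrow{\sigma}E\to\mathcal I_{X/V}(h)\to0,\qquad\mathcal O_V(h)=\det E\otimes\det F_2^{-1}.\tag{7}$$

If $X$ were empty, (7) would split, contradicting global generation of $E(m-1)$. By (6) and (7), $H^1_*(\mathcal I_{X/V})=0$. Hence $H^1_*(\mathcal I_{X/\mathbb P^r})=0$, so $X$ is connected and projectively normal. Finally, $H^0(\mathcal I_{X/V}(1))$ is a quotient of $H^0(E(1-h))$, which vanishes because $h\to\infty$ with $m$. So $X$ is non-degenerate.

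### Comparison of deformations

For a coherent sheaf $G$ on $V$, let $\mathcal D_G$ be the functor of pairs $(f_A,G_A)$. Here $f_A$ lifts the forms $f$, and so defines a flat deformation $V_A$. The sheaf $G_A$ is an $A$-flat deformation of $G$ on $V_A$. A split bundle $F$ has an evident split extension $F_A$.

Let $G_{A'}$ and $Q_{A'}$ be flat sheaves on $V_{A'}$. The sequence $0\to Q\otimes J\to Q_{A'}\to Q_A\to0$, together with flatness, gives exact sequences
$$\operatorname{Ext}^i_{V_{A'}}(G_{A'},Q_{A'})\to\operatorname{Ext}^i_{V_A}(G_A,Q_A)\to\operatorname{Ext}^{i+1}_V(G,Q)\otimes J.\tag{8}$$

**Step 1. There is a smooth map $\mathcal D_M\to\operatorname{Hilb}_C$.** By Nakayama's lemma, $M_A$ is locally cyclic. It is therefore a line bundle on a flat deformation $C_A\subset V_A$, and this defines the map. Given a lifting $C_{A'}$, the forms $f_A$ lift to its ideal because $H^1(\mathcal I_C(d))=0$. The line bundle lifts because $H^2(\mathcal O_C)=0$.

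**Step 2. The functors $\mathcal D_M$, $\mathcal D_K$, $\mathcal D_E$ have equivalent hulls.** Consider an exact sequence $0\to G'\to F\to G\to0$ with $F$ split and
$$\operatorname{Ext}^1(F,G)=\operatorname{Ext}^1(G',F)=0.\tag{9}$$
The functor of pairs consisting of $f_A$ and a flat quotient $F_A\to G_A$ maps to both $\mathcal D_G$ and $\mathcal D_{G'}$. Both maps are smooth:

- Given $(f_{A'},G_{A'})$, the surjection $F_A\to G_A$ lifts by (8). The lift is surjective with flat kernel.
- Given $(f_{A'},G'_{A'})$, the injection $G'_A\to F_A$ lifts by (8). The lift is injective with flat cokernel, since it is injective on the closed fibre.

It remains to check (9) for the two sequences (5). For the first, Serre duality and (6) give
$$\operatorname{Ext}^1(F_0,M)=\bigoplus_i H^1(M(n_i))=0,\qquad\operatorname{Ext}^1(K,F_0)^\vee=\bigoplus_i H^1(M(n_i+c))=0 .$$
The last vanishing uses $c\ge0$, and it is the point that fails for $V=\mathbb P^3$. For the second sequence, (9) follows from $H^1_*(K)=H^2_*(E)=0$ and Serre duality.

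**Step 3. From $E$ to $X$.** Let $\mathcal B$ be the functor of triples $(f_A,E_A,\sigma_A)$, where $\sigma_A:F_{2,A}\to E_A$ lifts $\sigma$. The map $\mathcal B\to\mathcal D_E$ is smooth because $H^1(E(m))=0$.

By the Hilbert–Burch theorem over $A$ [Ha, §8], the maximal minors of $\sigma_A$ define a flat deformation $X_A\subset V_A$. Since $H^1(\mathcal O_V)=0$, the determinant of $E$ extends uniquely to $V_A$. So $\operatorname{coker}\sigma_A\cong\mathcal I_{X_A/V_A}(h)$.

We claim that the resulting map $\mathcal B\to\operatorname{Hilb}_X$ is smooth. Let $X_{A'}\subset\mathbb P^r_{A'}$ lift $X_A$. Since $H^1(\mathcal I_{X/\mathbb P^r}(d))=0$, the forms $f_A$ lift to its ideal, giving $V_{A'}\supset X_{A'}$. By Serre duality,
$$\operatorname{Ext}^2_V(\mathcal I_{X/V}(h),F_2)^\vee=H^1(\mathcal I_{X/V}(h+m+c))^{\oplus(k-1)}=0 .$$
So by (8) the extension over $A$ lifts to an extension
$$0\to F_{2,A'}\xrightarrow{\sigma_{A'}}E_{A'}\to\mathcal I_{X_{A'}/V_{A'}}(h)\to0 .$$
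Its middle term is a flat lifting of $E_A$. The maximal minors of $\sigma_{A'}$ generate the first Fitting ideal of $\mathcal I_{X_{A'}/V_{A'}}$. This Fitting ideal is $\mathcal I_{X_{A'}/V_{A'}}$ itself, because that ideal is locally generated by a regular sequence of length two. The claim follows.

Steps 1–3 give $R_C\approx R_X$. This proves Proposition 4 and Theorem B. ∎

## 6. Proof of Theorem C

We return to §4 with $r=3$, and work analytically. We will show that every deformation of $C$ extends to $U$, and that each pinch point contributes one parameter of square zero.

### A punctured pinch point

Let $\nu(u,v)=(x,y,z)=(u,v^2,uv)$ and $g=z^2-x^2y$. Let $B$ be a small ball about $0\in\mathbb C^2$, and put $B^*=B\setminus0$. Along $\nu$ we have $dg=u\,w$, where
$$w=-2v^2\,dx-u\,dy+2v\,dz .$$
The form $w$ identifies $N$ with $\mathcal O$ on $B^*$. By Hartogs' theorem, $H^0(B^*,N)=\mathcal O(B)$.

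The maximal ideal of $\mathbb C\{u,v\}$ is generated by $u,v^2,v$ as a module over $\mathbb C\{u,v^2\}$. Therefore
$$\mathbb C\{u,v\}=\mathbb C\oplus\{w(\eta):\eta\text{ a germ of vector field on }(\mathbb C^3,0)\}.\tag{10}$$

Let $W_\varepsilon$ be the first-order deformation of $\nu|_{B^*}$ given by the section $-1$ of $N$. Let
$$\theta\in H^1(B^*,N)=H^2_{\{0\}}(N)$$
be the obstruction to lifting it to $\mathbb C[\varepsilon]/(\varepsilon^3)$. This group does not change when $B$ shrinks. Since $W_\varepsilon$ is defined algebraically on $\mathbb A^2\setminus0$, the class $\theta$ comes from algebraic local cohomology. It is therefore killed by $(u,v)^\ell$ for some absolute constant $\ell$.

**Lemma 5.** $\theta\ne0$.

*Proof.* Put $G=g+\varepsilon x$. Locally $W_\varepsilon$ is the map $\nu+\varepsilon\xi$ with $w(\xi)=-1$, so $G$ vanishes on it. Suppose that a lifting $W'$ exists. Then $G|_{W'}=\varepsilon^2h$, where $h$ is holomorphic on $B^*$ and hence on $B$.

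Fix a small $v_0\ne0$. Near $(0,v_0^2,0)$, let $\rho$ be the square root of $y$ with value $v_0$. Then
$$G=\zeta_+\zeta_-+\frac{\varepsilon^2}{4y},\qquad\zeta_\pm=z\mp\Bigl(\rho x-\frac{\varepsilon}{2\rho}\Bigr).$$
On the sheet of $W'$ through $(0,v_0)$, the function $\zeta_-$ reduces to $2uv$, so it is a non-zero-divisor modulo $\varepsilon^2$. Hence $\zeta_+$ is divisible by $\varepsilon^2$ on this sheet. Likewise $\zeta_-$ is divisible by $\varepsilon^2$ on the sheet through $(0,-v_0)$.

The two sheets are transversal, so their intersection is smooth over $\mathbb C[\varepsilon]/(\varepsilon^3)$. It therefore has a section through $(0,v_0^2,0)$. On that section $\zeta_+\zeta_-=0$. Evaluating $G$ there gives $h(0,v_0)=1/(4v_0^2)$. This is unbounded as $v_0\to0$, a contradiction. ∎

For $a\in A$ with $a^2=0$, let $W_a$ be the pull-back of $W_\varepsilon$ under $\varepsilon\mapsto a$. A *coordinate change* is an $A$-automorphism of $(\mathbb C^3,0)\times\operatorname{Spec}A$ that is the identity on the closed fibre.

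**Lemma 6.** *After shrinking $B$ and making a coordinate change, every deformation of $\nu|_{B^*}$ over $A$ is isomorphic to some $W_a$ with $a^2=0$. Its obstruction to lifting to $A'$ lies in $\theta\otimes J$.*

*Proof.* Let $a^2=0$, and let $a'\in A'$ lift $a$. Then $a'^2\in J$ and $a'^3=0$. Apply functoriality of obstructions to the map $\mathbb C[\varepsilon]/(\varepsilon^3)\to A'$ with $\varepsilon\mapsto a'$. It shows that the obstruction for $W_a$ is $\theta\otimes a'^2$. Coordinate changes lift to $A'$ and act trivially on $N\otimes J$, so they preserve obstructions. Thus the first assertion implies the second.

We prove the first assertion by induction on length. Let $W'$ be a deformation over $A'$. By induction we may assume that it restricts to $W_a$ over $A$. Then $\theta\otimes a'^2=0$, so $a'^2=0$ by Lemma 5.

Now $W'$ and $W_{a'}$ both lift $W_a$. Let $j$ generate $J$. By Lemma 2 and (10), they differ by $(c+w(\eta))\otimes j$ for some $c\in\mathbb C$ and some vector field $\eta$. Replacing $a'$ by $a'-cj$, which still has square zero, accounts for the first term. The coordinate change $\mathrm{id}+j\eta$ accounts for the second. ∎

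### The global argument

Let $Z\subset S$ be the finite subscheme with ideal $\prod_{p\in\Sigma}\mathfrak m_p^\ell$. Take $m$ so large that, in addition to (4), the sections of $\omega_S\otimes N^{-1}(C)$ surject onto its sections over $Z$. By Serre duality, the map
$$\operatorname{Ext}^2(\mathcal O_Z,N(-C))\to H^2(S,N(-C))\tag{11}$$
is then injective. Its source is the submodule of $H^2_\Sigma(N(-C))$ killed by $\mathcal I_Z$, because the lower local cohomology groups vanish.

**Step 1. Every deformation $C_A\subset\mathbb P^3_A$ lies on a deformation $(U_A,\nu_A)$.** We use induction on length. Suppose $C_A\subset U_A$ and a lifting $C_{A'}$ are given. Lemma 2 gives an obstruction $o\in H^1(U,N(-C))$. By (4) there is an exact sequence
$$0\to H^1(U,N(-C))\xrightarrow{\partial}\bigoplus_{p\in\Sigma}H^2_{\{p\}}(N(-C))\to H^2(S,N(-C)).$$
Since $C$ avoids $\Sigma$, the $p$-component of $\partial o$ is the obstruction to lifting $(U_A,\nu_A)$ on a punctured ball about $p$. By Lemma 6, $\partial o$ is killed by $\mathcal I_Z$. It maps to zero in $H^2(S,N(-C))$, so it vanishes by the injectivity of (11). Hence $o=0$.

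**Step 2. The map $R_C\to R_{\mathcal D}$ is surjective.** It suffices to show that $\mathcal D\to\operatorname{Hilb}_C$ is injective on tangent spaces. By Lemma 2, a vector in the kernel restricts on $U$ to an element of
$$H^0(U,N(-C))=H^0(S,N(-C))=0 .$$
So the deformation of $(U,\nu|_U)$ is trivial. By Hartogs' theorem the trivialization extends to $(S,\nu)$. The deformation of $C$ inside $S$ is then also trivial, since $N_{C/S}\to N_{C/\mathbb P^3}$ is injective.

**Step 3. The kernel $I$ is nilpotent.** Let $A=R_C/\mathfrak m^i$, with its universal curve $C_A$. Step 1 gives a deformation $U_A\supset C_A$. Lemma 6 gives elements $a_p\in A$, for $p\in\Sigma$, with $a_p^2=0$.

Put $\bar A=A/(a_p:p\in\Sigma)$. Over $\bar A$, the deformation near each $p$ is the product $B^*\times\operatorname{Spec}\bar A$, mapped by $\nu$ followed by a coordinate change. We can therefore glue in $B\times\operatorname{Spec}\bar A$. This gives a deformation of $(S,\nu,C)$ over $\bar A$, which is algebraic by GAGA.

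Thus $R_C\to\bar A$ factors through $R_{\mathcal D}$, that is, $IA\subset(a_p:p\in\Sigma)$. Let $s=|\Sigma|$. The $(s+1)$-st power of an ideal generated by $s$ elements of square zero vanishes. Hence $I^{s+1}\subset\mathfrak m^i$ for every $i$, so $I^{s+1}=0$.

By Lemma 1, $R_C/I=R_{\mathcal D}\approx T$. ∎

## 7. Proof of Corollary D

Take
$$T=\mathbb C[x_1,\dots,x_\delta]\big/\bigl(x_1^{\mu-\delta+1},\ x_ix_j\ (i\ge1,\ j\ge2)\bigr).$$
This is an arithmetic singularity of length $\mu$ and embedding dimension $\delta$. Let $X$ be the curve given by Theorem B or Theorem C, and let $\mathcal O$ be the local ring of the Hilbert scheme at $[X]$.

For some finite sets of variables $y$ and $z$, the ring $R'=R_X[[y]]$ surjects onto $T[[z]]$ with nilpotent kernel. The kernel is zero if $r\ge4$. So the nilradical $\mathfrak p'$ of $R'$ is prime. It follows that $\mathcal O$ has a unique minimal prime $\mathfrak p$, and $[X]$ lies on a unique component.

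The completion of $\mathcal O/\mathfrak p$ is reduced, so $\mathfrak pR'=\mathfrak p'$. The flat local map $\mathcal O_{\mathfrak p}\to R'_{\mathfrak p'}$ therefore preserves length and embedding dimension. These are exactly $\mu$ and $\delta$ if $r\ge4$, and at least $\mu$ and $\delta$ if $r=3$.

Finally, smoothness, non-degeneracy and projective normality are open conditions, so they pass from $X$ to the general member of the component. ∎
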